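\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\co}{\colon\thinspace}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\term}[1]{\textbf{\textit{#1}}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\oH}{\overline{H}}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[The generalized Geroch conjecture in high dimensions]{Volumes of balls and the generalized\\ Geroch conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

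\begin{abstract}
Using a weighted isoperimetric inequality and a family of truncated Gaussian kernels, we find the optimal constant, for enlargeable manifolds of high dimension, in a theorem of Guth, Braun--Sauer, and Alpert: If $M$ is a closed enlargeable Riemannian manifold of sufficiently large dimension, then for every radius, the universal cover of $M$ contains a ball of that radius with at least the Euclidean volume, and with strictly more unless $M$ is flat.  For tori, this is the generalized Geroch conjecture in all sufficiently large dimensions.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the theorem below.  We write $\omega_n$ for the volume of the unit ball in $\mathbb{R}^n$, and $V_R(\tM)$ for the largest volume of a ball of radius $R$ in the universal cover $\tM$ of $M$.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ with the following property.  Let $M$ be a closed, oriented, connected Riemannian manifold of dimension $n \geq n_0$, and suppose that $M$ is enlargeable.  Then for every $R > 0$ we have
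\[V_R(\tM) \geq \omega_n R^n.\]
Moreover, if equality holds for one value of $R$, then $M$ is flat.
\end{theorem}

Enlargeability is meant in the sense of Gromov and Lawson~\cite{gl83}, with no spin condition.  Tori are enlargeable, as are manifolds of nonpositive sectional curvature and all manifolds that map to one of these with nonzero degree.

The point of the theorem is the constant $\omega_n$, which flat tori show to be optimal.  With a small non-explicit constant, the inequality is proved by Guth in~\cite{guth11} for aspherical manifolds, and by Braun and Sauer in~\cite{braun21} for rationally essential manifolds, meaning those whose fundamental class has nonzero image in $H_n(B\pi_1(M); \mathbb{Q})$.  Alpert in~\cite{alpert22} applies the separating sets of Papasoglu~\cite{papasoglu20} and Nabutovsky~\cite{nabutovsky22} to get explicit constants.  The main theorem there has two parts: the simplicial volume of $M$ is at most $16^n (n!)^2 \cdot V_1(\tM) \cdot \Vol M$, and every rationally essential $M$ has $V_1(\tM) \geq \frac{1}{n!}$.  For manifolds of large systole, Zhang in~\cite{zhang26} improves the dependence on $V_1(\tM)$ in the first part to a power of its logarithm.  Theorem~\ref{thm:main} concerns the second part, and raises the constant by the factor $n!\,\omega_n \sim \sqrt{2}\,(2\pi n/e)^{n/2}$.

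The sharp inequality goes back to a conjecture of Gromov~\cite{gromov86}, and Guth in~\cite{guth10} calls the case of the torus the generalized Geroch conjecture.  As $R \rightarrow 0$ it becomes the nonexistence of metrics of positive scalar curvature, due to Schoen and Yau~\cite{schoen79} and Gromov and Lawson~\cite{gl83}; see~\cite{bizhu26} for enlargeable manifolds that are not spin, and~\cite{openai26} for rationally essential manifolds.  As $R \rightarrow \infty$ it becomes the theorem of Burago and Ivanov on the asymptotic volume of tori~\cite{burago95}.  Chodosh and Vikman in~\cite{chodosh26} prove the conjecture for $n = 2$ by means of the uniformization theorem.  We know of no earlier proof in any dimension greater than $2$.

One would like to have Theorem~\ref{thm:main} for all rationally essential manifolds in all dimensions, and we fall short of that statement in two ways.  First, the number $n_0$ can be computed from the proof but is very large, and for $3 \leq n < n_0$ we obtain only the smoothed inequality of Corollary~\ref{cor:low}.  Second, enlargeable manifolds are rationally essential, but Brunnbauer and Hanke show in~\cite{brunnbauer10} that the converse is false.  Corollary~\ref{cor:homology} says what the theorem gives in terms of group homology.

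In Section~\ref{sec:background} we construct a weight on $M$ for which $\tM$ satisfies the Euclidean isoperimetric inequality.  Section~\ref{sec:constant} proves Theorem~\ref{thm:main} in the easy case where this weight is constant, and Section~\ref{sec:proof}, which is the main part of the paper, reduces the general case to that one.  The corollaries are in Section~\ref{sec:corollaries}.

\section{Preliminaries on isoperimetric weights}\label{sec:background}

This section turns the topological hypothesis into an analytic one.  In the first subsection we construct the weight, and in the second we derive from it an entropy inequality for radial test functions.  Throughout, $M$ is a closed, oriented, connected Riemannian manifold of dimension $n \geq 2$, and $\Gamma = \pi_1(M)$.  We identify functions on $M$ with $\Gamma$-invariant functions on $\tM$, and all integrals on these manifolds are with respect to Riemannian volume.

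\subsection{Constructing the weight}

We call $M$ \term{enlargeable} if for every $\varepsilon > 0$, some Riemannian cover of $M$ has an $\varepsilon$-Lipschitz map to the unit sphere $S^n$ that is constant outside a compact set and has nonzero degree.

Our use of this property combines two known ideas: Gromov's proof of the isoperimetric inequality by mass transport (see the appendix of~\cite{milman86}), and the barycenter method of Besson, Courtois, and Gallot~\cite{besson95}.  Let $\mathbb{B}$ be the closed unit ball in $\mathbb{R}^n$, and let $\nu$ be a compactly supported measure on $\mathbb{R}^n$ of mass $\omega_n$.  Brenier's theorem~\cite{brenier91, mccann95} says that there is a convex Lipschitz function $\varphi$ on $\mathbb{B}$, unique if we require $\varphi(0) = 0$, whose gradient pushes Lebesgue measure forward to $\nu$.  We define the \term{potential} of $\nu$ to be
\[\psi(z) = \max_{p \in \mathbb{B}} \bigl(\langle p, z\rangle - \varphi(p)\bigr).\]
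It is convex and $1$-Lipschitz, and its subdifferential satisfies $\Vol \partial\psi(Y) = \nu(Y)$ for all Borel sets $Y$.  We need two properties of potentials.
\begin{enumerate}[(P1)]
\item If measures supported in a fixed compact set converge weakly, then their potentials converge uniformly.  This follows from the Arzel\`a--Ascoli theorem and the uniqueness of $\varphi$, because when convex functions converge, their gradients converge almost everywhere.
\item At almost every $z$, the function $\psi$ is differentiable and there is a symmetric matrix $H \geq 0$ such that $\partial\psi(z + h) = \nabla\psi(z) + Hh + o(\abs{h})$.  This is Alexandrov's theorem~\cite[Theorem 14.25]{villani09}.  Taking $Y$ to be a small ball around $z$, we see that the density of $\nu$ at $z$ is at most $\det H$.
\end{enumerate}

\begin{lemma}\label{lem:fixed}
Suppose that $M$ is enlargeable.  Let $F_j$ and $q_j$ be finitely many pairs of nonnegative, compactly supported functions on $\tM$, such that $F_j$ is $C^1$, $q_j$ is continuous, and $\int q_j = \omega_n$.  Then there is a point $y \in \tM$ with
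\[\sum_j \sum_{\gamma \in \Gamma} \bigl(\abs{\nabla F_j} - n F_j q_j^{1/n}\bigr)(\gamma y) \geq 0.\]
\end{lemma}

\begin{proof}
We multiply all $F_j$ by one constant so that $\sum_{j, \gamma} F_j(\gamma y) \leq 1$ for all $y$.  If the lemma fails, then by compactness of $M$ the sum in the statement is at most $-n\varepsilon$ everywhere, for some $\varepsilon > 0$.

Take a map from a cover $\tM/\Gamma'$ to $S^n$ as in the definition of enlargeability, and compose it with stereographic projection from its value outside the compact set.  This gives a proper map $\phi_0$ of nonzero degree from an open subset of $\tM/\Gamma'$ to $\mathbb{R}^n$.  We may assume that $d\phi_0$ has operator norm less than $\varepsilon$ almost everywhere on the compact set $Y = \{\abs{\phi_0} \leq 2\}$.  Summing $F_j(\gamma y)$ and $q_j(\gamma y)$ as $\gamma$ ranges over one left coset of $\Gamma'$ at a time, we obtain a locally finite family of pairs of functions on $\tM/\Gamma'$, which we denote by $F_i$ and $q_i$.  They satisfy $\int q_i = \omega_n$, $\sum_i F_i \leq 1$, and
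\begin{equation}\label{eq:violation}
\varepsilon + \frac{1}{n}\sum_i \abs{\nabla F_i} \leq \sum_i F_i q_i^{1/n}.
\end{equation}
We keep only the finitely many $i$ for which the support of $F_i$ meets $Y$.

Let $\mathcal{K}$ be the convex set of continuous maps $\phi \co Y \rightarrow \mathbb{R}^n$ with $\abs{\phi - \phi_0} \leq 1$.  Given $\phi \in \mathcal{K}$, we push the measure $q_i\, dy$ on $Y$ forward by $\phi$, and add an atom at the origin to make the mass $\omega_n$.  We call the result $\nu_i$ and its potential $\psi_i$.  Let $\widehat{\phi}(y)$ be the point $z$ that minimizes
\[\tfrac{1}{2}\abs{z - \phi_0(y)}^2 + \sum_i F_i(y)\psi_i(z).\]
It is characterized by the existence of $p_i(y) \in \partial\psi_i(\widehat{\phi}(y))$ with
\begin{equation}\label{eq:barycenter}
\widehat{\phi}(y) - \phi_0(y) + \sum_i F_i(y)p_i(y) = 0.
\end{equation}
Because $\abs{p_i} \leq 1$, we have $\widehat{\phi} \in \mathcal{K}$.  Subtracting the equations for two points and using the monotonicity of $\partial \psi_i$ gives
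\[\abs{\widehat{\phi}(y) - \widehat{\phi}(y')} \leq \abs{\phi_0(y) - \phi_0(y')} + \sum_i \abs{F_i(y) - F_i(y')}.\]
Thus the map $\phi \mapsto \widehat{\phi}$ has relatively compact image.  It is continuous by (P1) and the uniform convexity of the function being minimized.  Schauder's theorem gives a fixed point $\phi = \widehat{\phi}$, which is Lipschitz.

The straight-line homotopy from $\phi_0$ to $\phi$ keeps the set $\{\abs{\phi_0} = 2\}$ out of the open unit ball, so by degree theory $\phi$ maps $\{\abs{\phi_0} < 2\}$ onto a set containing that ball.  By the area formula, the subset of $\{\abs{\phi_0} < 2\}$ where $\det d\phi \neq 0$ has positive volume.  Also by the area formula, for almost every $y$ in this subset, the point $z = \phi(y)$ satisfies (P2) for every $\psi_i$, and the density of $\nu_i$ at $z$ is at least $q_i(y)/\abs{\det d\phi(y)}$.  We choose such a $y$ at which $\phi_0$ is differentiable.  The matrices $H_i$ from (P2) satisfy $\det H_i \cdot \abs{\det d\phi} \geq q_i$ at $y$, and differentiating~\eqref{eq:barycenter} at $y$ gives
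\[\Bigl(\Id + \sum_i F_i H_i\Bigr) d\phi = d\phi_0 - \sum_i \nabla\psi_i(z) \otimes dF_i.\]
We take $\abs{\det}^{1/n}$ of both sides.  On the left, Minkowski's determinant inequality gives at least $\sum_i F_i q_i^{1/n}$.  On the right we get at most $\frac{1}{n}$ times the sum of the singular values; this sum is a norm, so the result is less than $\varepsilon + \frac{1}{n}\sum_i \abs{\nabla F_i}$.  This contradicts~\eqref{eq:violation}.
\end{proof}

We define an \term{isoperimetric weight} on $M$ to be a function $\rho \geq 0$ in $L^{n/(n-1)}(M)$ with $\int_M \rho = 1$, such that
\begin{equation}\label{eq:iso}
n\int_{\tM} F q^{1/n} \rho \leq \Bigl(\frac{1}{\omega_n}\int_{\tM} q\Bigr)^{1/n} \int_{\tM} \abs{\nabla F}\, \rho
\end{equation}
for every compactly supported Lipschitz $F \geq 0$ and every integrable $q \geq 0$.  For example, on a $2$-torus the factor $\rho$ that makes $\rho^2$ times the metric flat is such a weight after normalization, and it gives the measure over which the areas of balls are averaged in~\cite{chodosh26}.

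\begin{proposition}\label{prop:weight}
If $M$ is enlargeable, then it has an isoperimetric weight.
\end{proposition}

\begin{proof}
The sums in Lemma~\ref{lem:fixed} form a convex cone of continuous functions on $M$, and the lemma says that this cone misses the open cone of negative functions.  By the Hahn--Banach theorem, some probability measure on $M$ gives all of these sums nonnegative integral.  Its lift to $\tM$ satisfies~\eqref{eq:iso}, in place of $\rho\, dy$, whenever $F$ is $C^1$ and $q$ is continuous with compact support.  Taking $F = 1$ on a large ball, we see that integration against the measure is bounded in the $L^n$ norm on continuous functions supported in that ball.  Thus the measure has a density $\rho \in L^{n/(n-1)}(M)$, and~\eqref{eq:iso} extends to all $F$ and $q$ by approximation.
\end{proof}

\subsection{An entropy inequality for radial kernels}

For $x, y \in \tM$ we put
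\[s = s(x, y) = \tfrac{1}{2}\bigl(1 - d(x, y)^2\bigr),\]
so that $\abs{\nabla_y s}^2 = d^2 = 1 - 2s$ almost everywhere.  A \term{kernel} is a bounded function $\chi(s)$ on $(0, \frac{1}{2}]$, extended by zero to $s \leq 0$.  We write
\[(\chi * f)(x) = \int_{B(x, 1)} \chi(s) f(y)\, dy, \qquad \abs{\chi} = \int_{\mathbb{B}} \chi\bigl(\tfrac{1}{2}(1 - \abs{p}^2)\bigr)\, dp.\]
A $\Gamma$-invariant function of $(x, y)$ has an integral over $(\tM \times \tM)/\Gamma$, denoted by $\iint$, which can be computed by letting either variable range over $M$ and the other over $\tM$.  In particular, $\int_M f_1\, (\chi * f_2) = \int_M f_2\, (\chi * f_1)$.

For $\chi \geq 0$ and $f \geq 0$, the \term{entropy} of $f$ at $x$ is
\[\Ent_\chi(f)(x) = \int_{B(x, 1)} \chi(s) f(y) \log\frac{f(y)}{m}\, dy, \qquad \text{where } m = \frac{(\chi * f)(x)}{\abs{\chi}},\]
and it is $0$ if $m = 0$.  The convexity of $t \log t$ gives
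\begin{equation}\label{eq:jensen}
\Ent_{\chi_1 + \chi_2}(f) \geq \Ent_{\chi_1}(f) + \Ent_{\chi_2}(f), \qquad \Ent_\chi(f) \geq -(\chi * f)\log\frac{\chi * 1}{\abs{\chi}}.
\end{equation}

We say that $\chi$ is \term{admissible} if it is smooth on $[0, \frac{1}{2}]$, with $\chi(0) = 0$ and with $\chi' > 0$ for $s > 0$, and both $\chi'$ and $\chi/\chi'$ are nondecreasing.  The examples we need are the positive multiples of $s$, of $e^{as} - 1$, and of $e^{as} - 1 - as$, for $a > 0$.  We put
\[L\chi = (1 - 2s)\chi' - n\chi.\]
The divergence theorem for the vector field $\chi \cdot p$ on $\mathbb{B}$ shows that $\abs{L\chi} = 0$, so the next inequality is an equality on $\mathbb{R}^n$ when $\rho$ and $v$ are constant.  It is a compactly supported relative of the logarithmic Sobolev inequality, and we prove it in the manner of Cordero-Erausquin, Nazaret, and Villani~\cite{cordero04}.

\begin{lemma}\label{lem:entropy}
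Let $\rho$ be an isoperimetric weight, let $\chi$ be an admissible kernel, and let $v = e^\beta$ with $\beta$ a Lipschitz function on $M$.  Then for all $x \in \tM$ we have
\[\Ent_\chi(v\rho)(x) \leq \int_{B(x, 1)} \Bigl(L\chi + \chi\,\langle \nabla_y s, \nabla\beta\rangle + \frac{\chi^2}{2\chi'}\abs{\nabla\beta}^2\Bigr) v\rho\, dy.\]
\end{lemma}

\begin{proof}
Let $F = \chi(s)v$, and let $m = \frac{1}{\abs{\chi}}\int F\rho$, which we may assume to be positive.  Let $\nu$ be the measure $\chi'(s)v\rho\, dy$ on $B(x, 1)$, and choose $c > 0$ so that $\nu$ has the same mass as the measure $c\,\chi'(\frac{1}{2}(1 - \abs{p}^2))\, dp$ on $\mathbb{B}$.  Because $\nu$ has no atoms, monotone rearrangement gives a function $A \co B(x, 1) \rightarrow [0, 1]$ that is distributed under $\nu$ as $\abs{p}$ is under the second measure, and that satisfies $A(y) \leq A(y')$ whenever $F(y) > F(y')$.  We put
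\[t = \tfrac{1}{2}(1 - A^2), \qquad q = \frac{\chi'(s)v\rho}{c\,\chi'(t)}.\]
Then $A$ is distributed under $q\, dy$ as $\abs{p}$ is under Lebesgue measure.  Thus, for $\nu$-almost every $y$ we have $\int_{\{F > F(y)\}} q = \omega_n A(y)^n$, except on level sets of $F$ of positive volume, where $\nabla F = 0$ almost everywhere.  We apply~\eqref{eq:iso} to the function $\min(\max(F - \lambda, 0), h)$ and the restriction of $q$ to $\{F > \lambda\}$, sum over $\lambda = 0, h, 2h, \ldots$, and let $h \rightarrow 0$.  The result is
\[n\int F q^{1/n}\rho \leq \int A\abs{\nabla F}\rho \leq \int \Bigl(\frac{\abs{\nabla F}^2}{2\chi'(s)v} + \frac{\chi'(s)vA^2}{2}\Bigr)\rho.\]
We expand $\nabla F = v(\chi'\nabla_y s + \chi\nabla\beta)$, substitute $A^2 = 1 - 2s + 2(s - t)$, and use $nq^{1/n} \geq n + \log q$.  This shows that the right-hand side of the lemma is at least
\[\int F\rho\log\frac{v\rho}{c} + \int \Bigl(T(s)\log\frac{\chi'(s)}{\chi'(t)} + t - s\Bigr)\, d\nu, \qquad \text{where } T = \frac{\chi}{\chi'}.\]
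The second integrand is at least $T(t) - T(s)$.  Indeed, the difference vanishes at $t = s$, and its derivative in $t$ is $(T(t) - T(s))\chi''(t)/\chi'(t)$, which is nonpositive for $t < s$ and nonnegative for $t > s$.  Finally, the distribution of $A$ gives
\[\int \bigl(T(t) - T(s)\bigr)\, d\nu = (c - m)\abs{\chi} \geq m\abs{\chi}\log\frac{c}{m} = \int F\rho\log\frac{c}{m},\]
and adding this to the first integral gives $\Ent_\chi(v\rho)(x)$.
\end{proof}

\section{Constant-weight case}\label{sec:constant}

Here we treat the special case of Theorem~\ref{thm:main} in which the weight is constant.  It needs no restriction on the dimension, and it is the source of the rigidity statement.

\begin{theorem}\label{thm:constant}
Suppose that $M$ has a constant isoperimetric weight, and that $V_1(\tM) \leq \omega_n$.  Then $M$ is flat.
\end{theorem}

\begin{proof}
We apply~\eqref{eq:iso} with $q$ the characteristic function of a set and $F$ a Lipschitz approximation of $q$.  For smooth bounded domains $\Omega \subseteq \tM$, this gives
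\[\Area \partial\Omega \geq n\omega_n^{1/n}(\Vol \Omega)^{(n-1)/n}.\]
For balls, it shows that $(\Vol B(x, r)/\omega_n)^{1/n} - r$ is a nondecreasing function of $r$.  This function is zero at $r = 0$ and is at most zero at $r = 1$, so $\Vol B(x, r) = \omega_n r^n$ for all $x$ and all $r \leq 1$.

Thus all small balls attain equality in the isoperimetric inequality, and the first variation formula shows that every small geodesic sphere of radius $r$ has mean curvature $(n-1)/r$.  Along a geodesic $\gamma$ from $x$, the shape operator $W$ of these spheres satisfies the Riccati equation $W' + W^2 + R(\cdot, \gamma')\gamma' = 0$.  Taking the trace gives
\[\Ric(\gamma', \gamma') = -\abs{W - r^{-1}\Id}^2.\]
The right-hand side tends to zero as $r \rightarrow 0$, so the Ricci curvature vanishes at $x$, and hence everywhere.  Then $W = r^{-1}\Id$, and the Riccati equation shows that all sectional curvatures vanish.
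\end{proof}

\section{Main proof}\label{sec:proof}

\subsection{The idea of truncated Gaussians}

What remains is to show that in high dimensions, the hypothesis $V_1(\tM) \leq \omega_n$ forces the weight to be constant.  We first describe the argument informally.

When $\rho$ is not constant, the isoperimetric inequality controls the growth of the weighted volume of a ball, but with an error that depends on how $\rho$ varies over the ball.  To first order, these errors cancel when we average over the center with respect to $\rho$.  The second-order errors do not cancel, and we deal with them in two ways.  The first way works over a long range of scales, but only for Gaussian kernels: we put an extra weight on each of the two variables of the kernel, so that both of its marginals stay close to $\rho$.  Our hypothesis says nothing about distances greater than $1$, so the Gaussian has to be truncated, and we have to stop while only a small part of its mass has been cut off.  The second way uses no extra weights, and works only over a short range of scales ending at the unit ball.

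In high dimensions a Gaussian is concentrated near a sphere, so the two ranges meet, at a radius $r_0$ close to $1$.  We define a quantity $E \geq 0$ that vanishes only if $\rho$ is constant, and we estimate the integral $\int_M \sqrt{\rho\, m_{r_0}}$, where $m_{r_0}$ is the smoothing of $\rho$ at scale $r_0$.  The second method shows that this integral is at most $1 - E/80$, and the first shows that it is at least $1 - E/100$.

We turn to the precise setup.  Let $N = n + 2$.  We use the two kernels
\[I = \frac{1}{\omega_n}, \qquad S = \frac{Ns}{\omega_n},\]
which have $\abs{I} = \abs{S} = 1$.  For each $r > 0$ we also put
\[a = \frac{N}{r^2}, \qquad g = \Bigl(\frac{a}{2\pi}\Bigr)^{n/2}e^{-a/2}, \qquad k = g\,(e^{as} - 1 - as), \qquad \kappa = \abs{k}, \qquad \sigma = \frac{ga\omega_n}{N}.\]
The function $ge^{as}$ is the Gaussian density of variance $1/a$, and $k$ is our truncation of it.  Note that $k' = a(k + \sigma S)$.  We use a dot for the derivative $r\frac{d}{dr}$.  Then $\dot{a} = -2a$ and $\dot{g} = (a - n)g$, and direct computation gives
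\begin{equation}\label{eq:kernels}
LS = N(I - S), \qquad Lk = \dot{k} + a\sigma S, \qquad \dot{\kappa} = -a\sigma,
\end{equation}
where the third equation follows from the second because $\abs{Lk} = 0$.  Thus $d\kappa/da = \sigma/2$.  As a function of $a$, this is the density of a chi-squared random variable $X$ with $N + 2$ degrees of freedom, which is a multiple of $a^{N/2}e^{-a/2}$.  It follows that $\kappa = \mathbb{P}(X \leq a)$.

Let $K \geq 3$ be an absolute constant, to be chosen in~\eqref{eq:delta}, and let $r_0 < 1$ be the value of $r$ at which $a$ equals $a_0 = N + K\sqrt{N}$.  We always assume that $n$ is large in terms of $K$.  The letter $C$ denotes absolute constants that do not depend on $K$, and $o(1)$ denotes quantities that depend only on $n$ and $K$ and tend to zero as $n \rightarrow \infty$.  Because $\mathbb{E}(X - N)^2 \leq 3N$, we have
\begin{equation}\label{eq:tail}
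\mathbb{P}(X > a_0) \leq 3/K^2, \qquad \kappa(r_0) \geq \tfrac{1}{2}, \qquad r_0 \geq \tfrac{1}{2}.
\end{equation}
For $r \geq r_0$, the inequality $\log(1 - t) \leq -t - t^2/2$ gives
\begin{equation}\label{eq:hazard}
\frac{\kappa}{a\sigma} = \frac{1}{2}\int_0^1 (1 - t)^{N/2}e^{at/2}\, dt \leq \frac{1}{2}\int_{\mathbb{R}} e^{K\sqrt{N}t/2 - Nt^2/4}\, dt = \sqrt{\frac{\pi}{N}}\,e^{K^2/4} = o(1).
\end{equation}
This estimate is the main reason for assuming that $n$ is large.  It says that beyond $r_0$, the mass $\kappa$ decays faster than a large negative power of $r$.  Thus $r\kappa \rightarrow 0$ as $r \rightarrow \infty$, and the measure
\[d\nu = \frac{\kappa(r)\, dr}{r_0\,\kappa(r_0)} \quad \text{on } [r_0, \infty)\]
has total mass $\abs{\nu} = o(1)$.  The following definition collects our standing assumptions and notation.

\begin{definition}\label{def}
For the rest of this section, $\rho$ is an isoperimetric weight on $M$, and $V_1(\tM) \leq \omega_n$.  Integrals with no domain or measure indicated are over $M$.  To each kernel $P \geq 0$ with $\abs{P} = 1$ we associate the functions
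\begin{gather*}
m_P = P * \rho, \qquad w_P = P * 1, \qquad j_P = \rho w_P - m_P,\\
H_P(x) = \int_{B(x, 1)} P(s)\bigl(\sqrt{\rho(x)} - \sqrt{\rho(y)}\bigr)^2\, dy
\end{gather*}
on $M$.  For $P = k/\kappa$ we write $m_r$, $w_r$, $j_r$, $H_r$, and $\Ent_r$.  With the convention $0/0 = 0$, we put
\[D = \int (m_S - \rho), \qquad Q = \frac{(m_S - \rho)^2}{m_S + \rho}, \qquad \oH = \int H_r\, d\nu(r),\]
and we define the \term{defect} of $\rho$ to be the number
\[E = \abs{D} + \int Q + \int \oH.\]
\end{definition}

The volume hypothesis says that $w_I \leq 1$, and so $w_S \leq N/2$.  For every $P$, the symmetry of the kernel and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:flux}
\int j_P = 0, \qquad H_P \leq \rho w_P + m_P, \qquad \abs{j_P} \leq H_P + 2\sqrt{H_P m_P}.
\end{equation}
At points where $\rho > 0$ we also have
\begin{equation}\label{eq:ent-lower}
\Ent_P(\rho) \geq H_P - j_P - (m_P - \rho) - \frac{(m_P - \rho)^2}{\rho}.
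\end{equation}
To see this, we write $\log\frac{\rho(y)}{m_P} = \log\frac{\rho(y)}{\rho(x)} - \log\frac{m_P}{\rho(x)}$, and we apply $\log t \geq 2 - 2t^{-1/2}$ to the first term and $\log t \leq t - 1$ to the second.

\subsection{Estimating down from the unit ball}

Lemma~\ref{lem:entropy} with $v = 1$, together with~\eqref{eq:kernels}, gives the pointwise inequalities
\begin{equation}\label{eq:steps}
N(m_I - m_S) \geq \Ent_S(\rho), \qquad \dot{m}_r \geq \Ent_r(\rho) + \frac{a\sigma}{\kappa}(m_r - m_S).
\end{equation}
At points where $\rho$ is much smaller than its local averages, we use the following rough bounds instead.  They also show that $E$ is finite.

\begin{lemma}\label{lem:rough}
In the setting of Definition~\ref{def}, we have $m_S \leq 2m_I$, and we have $m_r \leq 2e^{K^2}m_S$ for all $r \geq r_0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:jensen} we have $\Ent_S(\rho) \geq -m_S\log N$, so the first claim follows from~\eqref{eq:steps}.

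For the second, we apply~\eqref{eq:iso} with $F = k(s)$ and with $q$ the characteristic function of $B(x, 1)$, to get $\int_{B(x, 1)} k'(s)\, d(x, y)\rho(y)\, dy \geq n\kappa m_r$.  Because $1 - 2s = d^2 \geq 2d - 1$, it follows that
\[(Lk) * \rho \geq n\kappa m_r - k' * \rho = (n - a)\kappa m_r - a\sigma m_S.\]
By~\eqref{eq:kernels}, this says that $r\frac{d}{dr}(g\kappa m_r) \geq 2g\dot{\kappa}\, m_S$.  Integrating from $r$ to $\infty$ gives $m_r \leq 2m_S\max_{r' \geq r} g(r')/g(r)$.  As a function of $a$, the number $g$ increases until $a = n$ and then decreases, so the logarithm of this maximum is at most
\[\int_n^{a_0}\frac{a - n}{2a}\, da \leq \frac{(a_0 - n)^2}{4n} \leq K^2. \qedhere\]
\end{proof}

The next lemma shows that the defect controls the quantities that appear when we truncate the Gaussian.  To state it, we put
\[\mu = \rho + m_I, \qquad \norm{f}_*^2 = \int \frac{f^2}{\mu}, \qquad Z = \{m_I > 2\rho\}.\]
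All functions whose norm we take vanish where $\mu$ does.

\begin{lemma}\label{lem:defect}
In the setting of Definition~\ref{def}, we have $D \leq o(1)\int Q$, and
\[\norm{j_S}_*^2 \leq 4NE, \qquad \norm{m_S - \rho}_*^2 + \norm{m_I - \rho}_*^2 + \int_Z \mu \leq CE.\]
\end{lemma}

\begin{proof}
Because $k \geq ga^2s^2/2$, the kernel that defines $\oH$ satisfies
\[\int \frac{k}{\kappa}\, d\nu \geq \frac{1}{\kappa(r_0)}\int_{r_0}^\infty k\,\frac{dr}{r} \geq \frac{Ns^2}{2\omega_n\kappa(r_0)}\int_{r_0}^\infty a\sigma\,\frac{dr}{r} = \frac{\omega_n S^2}{2N}.\]
The Cauchy--Schwarz inequality then gives
\[j_S(x)^2 \leq \int_{B(x, 1)} S^2\bigl(\sqrt{\rho(x)} - \sqrt{\rho(y)}\bigr)^2 dy \cdot \int_{B(x, 1)} \bigl(\sqrt{\rho(x)} + \sqrt{\rho(y)}\bigr)^2 dy \leq 4N\oH\mu,\]
which proves the bound on $j_S$.  Lemma~\ref{lem:rough} gives $\norm{m_S - \rho}_*^2 \leq 2\int Q$.

Next we claim that
\[-\Ent_S(\rho) \leq j_S + (m_S - \rho) + CQ\log N.\]
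Where $m_S \leq 2\rho$, this follows from~\eqref{eq:ent-lower}, or is trivial if $\rho = 0$.  Where $m_S > 2\rho$, it holds because $-\Ent_S(\rho) \leq m_S\log N$, $j_S + m_S \geq 0$, and $m_S + \rho \leq 9Q$.  Thus by~\eqref{eq:steps} there is a function $f \geq 0$ with
\begin{equation}\label{eq:slack}
m_I - m_S = f - \frac{1}{N}\bigl(j_S + (m_S - \rho) + CQ\log N\bigr).
\end{equation}
We have $\int m_I = \int \rho w_I \leq \int \rho$, so integrating~\eqref{eq:slack} gives
\[\int f + \Bigl(1 - \frac{1}{N}\Bigr)D \leq \frac{C\log N}{N}\int Q.\]
This proves the bound on $D$, and it shows that $\int f \leq CE$.  Because $\abs{m_I - m_S} \leq \mu$ and $Q \leq \abs{m_S - \rho}$, equation~\eqref{eq:slack} also gives
\[\abs{m_I - m_S} \leq \min(f, \mu) + \abs{j_S}/N + C\abs{m_S - \rho}.\]
We have $\norm{\min(f, \mu)}_*^2 \leq \int f$, so $\norm{m_I - \rho}_*^2 \leq CE$.  Finally, on $Z$ we have $\mu \leq 9(m_I - \rho)^2/\mu$.
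\end{proof}

We can now prove the first of our two main estimates.

\begin{lemma}\label{lem:upper}
In the setting of Definition~\ref{def}, we have
\[\int \sqrt{\rho\, m_{r_0}} \leq 1 - \frac{E}{80}.\]
\end{lemma}

\begin{proof}
Let $J = \int j_r\, d\nu(r)$.  We claim that at every point of $M$ we have
\begin{equation}\label{eq:pointwise}
2\sqrt{\rho\, m_{r_0}} - 2\rho \leq (1 + \abs{\nu})(m_S - \rho) + J - \tfrac{1}{20}\bigl(Q + \oH\bigr).
\end{equation}
This implies the lemma, because $\int J = 0$ by~\eqref{eq:flux}, and $(1 + \abs{\nu})D \leq -\abs{D} + o(1)\int Q$ by Lemma~\ref{lem:defect}.

First suppose that $m_S \geq 128e^{K^2}\rho$ at our point.  By Lemma~\ref{lem:rough}, the left-hand side of~\eqref{eq:pointwise} is at most $m_S/4$.  On the right-hand side we have $m_S - \rho \geq m_S/2$ and $Q \leq m_S$, while~\eqref{eq:flux} and Lemma~\ref{lem:rough} give
\[J - \oH \geq -2\int m_r\, d\nu \geq -o(1)m_S.\]
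This proves~\eqref{eq:pointwise} in the first case.

Otherwise $\rho > 0$ at our point.  All of the inequalities involved are homogeneous in $\rho$, so we may divide by its value there and assume that this value is $1$.  Then $m_S$ and all $m_r$ with $r \geq r_0$ are at most $\Lambda = 256e^{2K^2}$.  We put
\[b = m_S - 1, \qquad z = m_r - m_S, \qquad \eta = \frac{1}{20\Lambda},\]
so that $2\eta\abs{z} \leq \frac{1}{10}$.  From~\eqref{eq:steps} and $\dot{\kappa} = -a\sigma$ we get
\[\frac{1}{\kappa}\frac{d}{dr}\Bigl(r\kappa\,(z + \eta z^2)\Bigr) \geq z + (1 + 2\eta z)\Ent_r(\rho) + \frac{a\sigma}{\kappa}\eta z^2.\]
By~\eqref{eq:ent-lower} we have $\Ent_r(\rho) \geq H_r - j_r - (z + b) - (z + b)^2$, and by~\eqref{eq:flux} we have $2\eta\abs{zj_r} \leq \frac{1}{5}H_r + z^2$.  Thus the right-hand side is at least
\[\tfrac{1}{2}H_r - j_r - b - Cb^2 + \Bigl(\frac{a\sigma}{\kappa}\eta - C\Bigr)z^2.\]
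By~\eqref{eq:hazard}, the last term is nonnegative for large $n$.  We drop it and integrate from $r_0$ to $\infty$.  Because $b^2 \leq (\Lambda + 1)Q$, the result is
\[m_{r_0} - 1 \leq (1 + \abs{\nu})b + J - \tfrac{1}{2}\oH + o(1)Q.\]

To pass to the square root, let $c = \frac{b}{10(m_S + 1)}$, so that $\abs{c} \leq \frac{1}{10}$, $cb = \frac{1}{10}Q$, and $c^2 \leq \frac{1}{100}Q$.  By~\eqref{eq:flux} we have
\[\abs{cJ} \leq \tfrac{1}{10}\oH + 2\abs{c}\sqrt{\oH\Lambda\abs{\nu}} \leq \tfrac{1}{5}\oH + o(1)Q.\]
The arithmetic-geometric mean inequality now gives
\begin{align*}
2\sqrt{m_{r_0}} - 2 &\leq (1 - c)(m_{r_0} - 1) + \frac{c^2}{1 - c}\\
&\leq (1 + \abs{\nu})b + J - \bigl(\tfrac{1}{10} - \tfrac{1}{90} - o(1)\bigr)Q - \tfrac{1}{4}\oH,
\end{align*}
which implies~\eqref{eq:pointwise}.
\end{proof}

\subsection{Estimating up from small scales}

For $r \leq r_0$ we put extra weights on the two variables.  Given functions $\alpha, \beta \in L^2(\rho\, dx)$, we write
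\[u = e^\alpha, \qquad v = e^\beta, \qquad G = \int (\alpha^2 + \beta^2)\rho,\]
with the convention that $u = 0$ where $\rho = 0$.  The truncation of the Gaussian produces three error terms, namely
\begin{align*}
R_P &= \int u\,\bigl(P * (v\rho)\bigr) - \int (1 + \alpha + \beta)\rho \qquad \text{for } P = I \text{ and } P = S,\\
R_0 &= \int u\,\bigl(S * (v\rho)\bigr)\log w_S.
\end{align*}
The next lemma bounds them by quantities of second order.

\begin{lemma}\label{lem:errors}
There is an absolute constant $C_1$ such that, in the setting of Definition~\ref{def}, if $U \geq 1$ and $u, v \leq U$, then
\[R_I + \frac{R_0}{N} \leq C_1U^2(G + E), \qquad R_S \leq C_1U^2\sqrt{N}\,(G + E).\]
\end{lemma}

\begin{proof}
Outside $Z$ we have $\mu \leq 3\rho$, so by Lemma~\ref{lem:defect} every bounded function $f$ satisfies $\int f^2\mu \leq 3\int f^2\rho + CE\sup f^2$.  Thus
\begin{equation}\label{eq:weights}
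\int (u - 1)^2\mu \leq CU^2(G + E), \qquad \int (u^2 - 1)^2\mu \leq CU^4(G + E),
\end{equation}
and the same holds for $v$.  From $u(x)v(y) \leq \frac{1}{2}(u(x)^2 + v(y)^2)$ we get
\[2R_P \leq \int (u^2 - 1 - 2\alpha)\rho + \int (v^2 - 1 - 2\beta)\rho + \int u^2(m_P - \rho) + \int v^2\rho\,(w_P - 1).\]
The first two terms add up to at most $2U^2G$.  For any function $h$ with $\int h \leq E$, the bounds~\eqref{eq:weights} give
\[\int u^2h \leq E + CU^2\sqrt{G + E}\,\norm{h}_*,\]
and similarly for $v$.  Together with Lemma~\ref{lem:defect}, this bounds the third term by $CU^2(G + E)$.  The fourth term is nonpositive if $P = I$.  If $P = S$, we use the function
\[h = \rho\,(w_S - 1) = (m_S - \rho) + j_S,\]
which has $\int h = D \leq E$ and $\norm{h}_* \leq C\sqrt{NE}$.  This proves that $R_I \leq CU^2(G + E)$ and $R_S \leq CU^2\sqrt{N}(G + E)$.

It remains to bound $R_0$.  On $Z$ the integrand is at most $2U^2\mu\log N$, which contributes at most $CU^2E\log N$.  Outside $Z$ we use $\log w_S \leq h/\rho$, with $h$ as in the last display, to bound the contribution by
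\[\int_{M \setminus Z} h + 3\,\norm{u\,(S * (v\rho)) - \rho}_*\,\norm{h}_*.\]
The first term is at most $E + \norm{h}_*(\int_Z\mu)^{1/2} \leq C\sqrt{N}E$.  For the second we write
\[u\,\bigl(S * (v\rho)\bigr) - \rho = u\,\bigl(S * ((v - 1)\rho)\bigr) + (u - 1)m_S + (m_S - \rho).\]
By the Cauchy--Schwarz inequality and $m_S \leq 2\mu$, we have
\[\norm{S * ((v - 1)\rho)}_*^2 \leq 2\int S * \bigl((v - 1)^2\rho\bigr) = 2\int (v - 1)^2\rho\, w_S \leq NU^2G.\]
With~\eqref{eq:weights} and Lemma~\ref{lem:defect}, this gives $\norm{u\,(S * (v\rho)) - \rho}_* \leq CU^2\sqrt{N(G + E)}$.  Thus $R_0 \leq CU^2N(G + E)$.
\end{proof}

We can now choose $K$.  For $r \leq r_0$, we put
\[\theta(r) = C_1e^{32/r^2}\sigma\bigl(N + \sqrt{N}(a - N)\bigr), \qquad \lambda(r) = \frac{1}{32} + \int_0^r \frac{\theta(t)}{t^3}\, dt.\]
Changing variables from $r$ to $a$ gives
\[\int_0^{r_0}\frac{\theta(r)}{r^3}\, dr = C_1\,\mathbb{E}\Bigl[e^{32X/N}\Bigl(1 + \frac{X - N}{\sqrt{N}}\Bigr)1_{\{X > a_0\}}\Bigr].\]
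For $N \geq 512$ we have $\mathbb{E}\,e^{128X/N} = (1 - 256/N)^{-(N+2)/2} \leq C$.  By~\eqref{eq:tail} and H\"older's inequality with exponents $4$, $2$, and $4$, the integral is therefore at most $CK^{-1/2}$.  We fix $K$ large enough that
\begin{equation}\label{eq:delta}
\int_0^{r_0}\frac{\theta(r)}{r^3}\, dr \leq \frac{1}{200}.
\end{equation}
In particular, $\frac{1}{32} \leq \lambda \leq \frac{1}{16}$.

The weights $u$ and $v$ are chosen by minimizing
\[\Phi_r(\alpha, \beta) = r\Bigl(\int u\,\bigl(k * (v\rho)\bigr) - \kappa\int (1 + \alpha + \beta)\rho\Bigr) + \lambda r^3G.\]
Without the last term, this is the dual form of Schr\"odinger's problem of rescaling a kernel to have prescribed marginals; see~\cite{leonard14}.  The last term keeps the weights bounded and absorbs the error terms.  The functional is convex, lower semicontinuous, and coercive on pairs of functions in $L^2(\rho\, dx)$, so it has a minimum, which we denote by $\Phi(r)$.  The following lemma says that $\Phi$ is nearly monotone.

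\begin{lemma}\label{lem:monotone}
In the setting of Definition~\ref{def}, the function $\Phi$ is locally Lipschitz on $(0, r_0]$, and $\Phi'(r) \geq -\theta(r)E$ for almost every $r$.
\end{lemma}

\begin{proof}
Let $(\alpha, \beta)$ minimize $\Phi_r$, and put
\[\pi(x, y) = u(x)\,k(s)\,v(y)\rho(y), \qquad \xi = k * u.\]
The marginals of $\pi$ are $W_1\rho$ and $W_2\rho$, where $W_1 = u\,(k * (v\rho))/\rho$ and $W_2 = v\xi$.  Varying $\alpha$ and $\beta$ by bounded functions gives
\begin{equation}\label{eq:euler}
W_1 = \kappa - 2\lambda r^2\alpha, \qquad W_2 = \kappa - 2\lambda r^2\beta
\end{equation}
almost everywhere on $\{\rho > 0\}$.  The left-hand sides are nonnegative, so $u$ and $v$ are at most $U = e^{16/r^2}$, and hence $\xi$ is Lipschitz.  The equation $e^\beta\xi = \kappa - 2\lambda r^2\beta$ determines $\beta$ as a smooth function of $\xi \geq 0$.  We use it to define $\beta$ on all of $M$, so that $\beta$ is Lipschitz and
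\begin{equation}\label{eq:gradient}
\nabla\xi + \xi\nabla\beta = -2\lambda r^2e^{-\beta}\,\nabla\beta.
\end{equation}

As $r$ ranges over a compact interval, the minimizers have uniformly bounded $u$, $v$, and $G$.  It follows that $\Phi$ is locally Lipschitz, and that where it is differentiable, we may compute its derivative with the minimizer held fixed.  Let $\chi = k + \sigma S = g(e^{as} - 1)$.  By~\eqref{eq:kernels} we have $L\chi = \dot{k} + (a - N)\sigma S + N\sigma I$, and so
\begin{equation}\label{eq:derivative}
\begin{split}
\Phi'(r) = {}& \int \bigl(W_1 - \kappa(1 + \alpha + \beta)\bigr)\rho + (3\lambda r^2 + \theta)G\\
& + \int u\,\bigl((L\chi) * (v\rho)\bigr) - (a - N)\sigma R_S - N\sigma R_I.
\end{split}
\end{equation}

To estimate the term with $L\chi$, we multiply the inequality of Lemma~\ref{lem:entropy} by $u(x)$ and integrate over $x \in M$.  We have $\chi = k'/a$ and $\chi^2/(2\chi') = g(\cosh(as) - 1)/a \leq k/a$.  Thus, integrating in $x$ first, we see that the two terms containing $\nabla\beta$ contribute at most
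\[\frac{1}{a}\int \bigl(\langle\nabla\xi, \nabla\beta\rangle + \xi\abs{\nabla\beta}^2\bigr)v\rho,\]
which is nonpositive by~\eqref{eq:gradient}.  Using~\eqref{eq:jensen}, we conclude that
\[\int u\,\bigl((L\chi) * (v\rho)\bigr) \geq \int u\,\Ent_\chi(v\rho) \geq \int u\,\Ent_k(v\rho) - \sigma R_0.\]
Because $k * (v\rho) = W_1\rho/u$ on $\{\rho > 0\}$, we have
\[\int u\,\Ent_k(v\rho) = \int \Bigl(W_1\alpha + W_2\beta - W_1\log\frac{W_1}{\kappa}\Bigr)\rho + \iint \pi(x, y)\log\frac{\rho(y)}{\rho(x)}.\]
All of these integrals converge, since $W_1$, $W_2$, $\alpha$, $\beta$, and $\log\rho$ are in $L^2(\rho\, dx)$.

We claim that the last integral is nonnegative.  The functions $\pi(x, y)$ and $\pi(y, x)$ are positive on the same set and have the same total mass, so Jensen's inequality gives
\[0 \leq \iint \pi(x, y)\log\frac{\pi(x, y)}{\pi(y, x)} = \iint \pi(x, y)\log\frac{\rho(y)}{\rho(x)} + \int (\alpha - \beta)(W_1 - W_2)\rho.\]
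By~\eqref{eq:euler} we have $(\alpha - \beta)(W_1 - W_2) \leq 0$, which proves the claim.

We substitute these estimates into~\eqref{eq:derivative}.  Because $a > N$, Lemma~\ref{lem:errors} shows that $(a - N)\sigma R_S + N\sigma R_I + \sigma R_0 \leq \theta\,(G + E)$.  Thus
\[\Phi'(r) \geq \int \Bigl(W_1 - \kappa - W_1\log\frac{W_1}{\kappa} + (W_1 - \kappa)\alpha + (W_2 - \kappa)\beta\Bigr)\rho + 3\lambda r^2G - \theta E.\]
The first three terms in the parentheses add up to at least $-(W_1 - \kappa)^2/\kappa$.  Using~\eqref{eq:euler} again, we obtain
\[\Phi'(r) \geq \Bigl(-\frac{4\lambda^2r^4}{\kappa} - 2\lambda r^2 + 3\lambda r^2\Bigr)G - \theta E \geq -\theta E,\]
because $\lambda \leq \frac{1}{16}$, $r \leq 1$, and $\kappa \geq \frac{1}{2}$.
\end{proof}

Integrating this inequality gives the second main estimate.

\begin{lemma}\label{lem:lower}
In the setting of Definition~\ref{def}, we have
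\[\int \sqrt{\rho\, m_{r_0}} \geq 1 - \frac{E}{100}.\]
\end{lemma}

\begin{proof}
First we show that $\liminf_{r \rightarrow 0}\Phi(r) \geq 0$.  In this paragraph, $c_1$, $c_2$, and $c_3$ are positive constants that may depend on $M$ and $\rho$ but not on $r$.  For small $r$, we have $k \geq c_1r^{-n}$ when $d(x, y) \leq r$, and we can partition $M$ into at most $c_2r^{-n}$ Borel sets $Y_i$ of diameter at most $r$.  Let $p_i = \int_{Y_i}\rho$, so that $\sum_i p_i\log p_i \geq -\log(c_2r^{-n})$.  We apply Jensen's inequality to the probability measure that has density $\rho(x)\rho(y)/p_i$ on each $Y_i \times Y_i$ with $p_i > 0$.  For all $\alpha$ and $\beta$, it gives
\begin{align*}
\int u\,\bigl(k * (v\rho)\bigr) &\geq c_1r^{-n}\exp\Bigl(\int (\alpha + \beta)\rho + \sum_i p_i\log p_i - \int \rho\log\rho\Bigr)\\
&\geq c_3\exp\int (\alpha + \beta)\rho.
\end{align*}
The function $c_3e^t - \kappa(1 + t)$ is bounded below uniformly for $t \in \mathbb{R}$ and $\kappa \in [\frac{1}{2}, 1]$, so $\Phi(r)/r$ is bounded below, as needed.

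Lemma~\ref{lem:monotone} and~\eqref{eq:delta} now give $\Phi(r_0) \geq -E/200$.  To bound $\Phi(r_0)$ from above, we let $z = m_{r_0}/\rho$, and we take $\beta = 0$, with $\alpha = -\log z$ where $z \geq 1$ and $\alpha = 2(1 - \sqrt{z})$ where $z < 1$.  We have
\[e^\alpha z - 1 - \alpha + \tfrac{1}{8}\alpha^2 \leq 2(\sqrt{z} - 1).\]
For $z \geq 1$ this follows from the power series of $\exp(\frac{1}{2}\log z)$.  For $z < 1$ it follows from $((1 - t)e^t)^2 \leq e^{-t^2} \leq 1 - t^2/2$, with $t = 1 - \sqrt{z}$.  At $r = r_0$ we have $\lambda r^2/\kappa \leq \frac{1}{8}$, so
\[-\frac{E}{200} \leq \Phi(r_0) \leq \Phi_{r_0}(\alpha, 0) \leq 2r_0\kappa(r_0)\Bigl(\int \sqrt{\rho\, m_{r_0}} - 1\Bigr).\]
The lemma follows, because $2r_0\kappa(r_0) \geq \frac{1}{2}$ by~\eqref{eq:tail}.
\end{proof}

Comparing Lemma~\ref{lem:upper} with Lemma~\ref{lem:lower} finishes the argument.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
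We fix $K$ as in~\eqref{eq:delta}, and then choose $n_0$ so that the estimates of this section hold for all $n \geq n_0$.  Neither choice depends on $M$.  After rescaling the metric we may assume that $R = 1$.  A flat manifold has $V_1(\tM) = \omega_n$, so it is enough to show that if $V_1(\tM) \leq \omega_n$, then $M$ is flat.

Proposition~\ref{prop:weight} provides an isoperimetric weight $\rho$.  By Lemmas~\ref{lem:upper} and~\ref{lem:lower}, its defect satisfies $1 - E/100 \leq 1 - E/80$, so $E = 0$.  In particular $\int \oH = 0$, which means that $\rho(x) = \rho(y)$ for almost all pairs with $d(x, y) < 1$.  Because $M$ is connected, $\rho$ is constant, and Theorem~\ref{thm:constant} shows that $M$ is flat.
\end{proof}

\section{Group homology, systoles, and low dimensions}\label{sec:corollaries}

We end with three consequences of Theorem~\ref{thm:main}.  In each of them $M$ is a closed, oriented, connected Riemannian manifold of dimension $n$, with fundamental group $\Gamma$ and classifying map $c \co M \rightarrow B\Gamma$.

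The first has the same form as the second part of the main theorem of~\cite{alpert22}.  Brunnbauer and Hanke in~\cite{brunnbauer10} construct a subspace $H_n^{\mathrm{sm}}(B\Gamma; \mathbb{Q})$ of $H_n(B\Gamma; \mathbb{Q})$, depending only on $\Gamma$ and $n$, such that $c_*[M]$ is in this subspace if and only if $M$ is not enlargeable.

\begin{corollary}\label{cor:homology}
If $n \geq n_0$ and $V_1(\tM) < \omega_n$, then $c_*[M] \in H_n^{\mathrm{sm}}(B\Gamma; \mathbb{Q})$.  If in addition $\Gamma$ is abelian, or is the fundamental group of a closed oriented $n$-manifold of nonpositive sectional curvature, then $c_*[M] = 0$ in $H_n(B\Gamma; \mathbb{Q})$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, the manifold $M$ is not enlargeable.  For the groups listed, a nonzero class $c_*[M]$ would give a map of nonzero degree from $M$ to the $n$-torus or to the nonpositively curved manifold, and this would make $M$ enlargeable.
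\end{proof}

The second extends Minkowski's bound for the shortest vector of a lattice from flat tori to all enlargeable manifolds of high dimension.  We write $\sys M$ for the length of the shortest noncontractible loop in $M$.  The constant below is asymptotic to $\sqrt{2n/(\pi e)}$; for comparison, the bound of Nabutovsky in~\cite{nabutovsky22}, which applies to all essential manifolds, is linear in $n$.

\begin{corollary}\label{cor:systole}
If $n \geq n_0$ and $M$ is enlargeable, then $\sys M \leq 2\omega_n^{-1/n}(\Vol M)^{1/n}$.
\end{corollary}

\begin{proof}
Open balls of radius $R = \frac{1}{2}\sys M$ in $\tM$ project injectively to $M$, so $\Vol M \geq V_R(\tM) \geq \omega_nR^n$.
\end{proof}

The third holds in every dimension.  It is sharp and involves only balls of radius $1$, but it counts the volume near their boundaries with a smaller weight.

\begin{corollary}\label{cor:low}
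Suppose that $M$ is enlargeable, and let $\ell \geq n_0 - n$ be a positive integer.  Then
\[\max_{x \in \tM}\int_{B(x, 1)}\bigl(1 - d(x, y)^2\bigr)^{\ell/2}\, dy \geq \int_{\mathbb{B}}\bigl(1 - \abs{p}^2\bigr)^{\ell/2}\, dp,\]
with equality only if $M$ is flat.
\end{corollary}

\begin{proof}
The product of $M$ with a flat $\ell$-torus is enlargeable.  After we multiply by $\omega_\ell$, the left-hand side becomes $V_1(\tM \times \mathbb{R}^\ell)$ and the right-hand side becomes $\omega_{n + \ell}$, so the statement follows from Theorem~\ref{thm:main} for the product.
\end{proof}

\begin{thebibliography}{CENV04}

\bibitem[Alp22]{alpert22}
Hannah Alpert, \emph{Simplicial volume and $0$-strata of separating filtrations}, arXiv:2211.06362, 2022.

\bibitem[BCG95]{besson95}
G.~Besson, G.~Courtois, and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), no.~5, 731--799.

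\bibitem[BH10]{brunnbauer10}
Michael Brunnbauer and Bernhard Hanke, \emph{Large and small group homology}, J. Topol. \textbf{3} (2010), no.~2, 463--486.

\bibitem[BI95]{burago95}
D.~Burago and S.~Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. \textbf{5} (1995), no.~5, 800--808.

\bibitem[Bre91]{brenier91}
Yann Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), no.~4, 375--417.

\bibitem[BS21]{braun21}
Sabine Braun and Roman Sauer, \emph{Volume and macroscopic scalar curvature}, Geom. Funct. Anal. \textbf{31} (2021), no.~6, 1321--1376.

\bibitem[BZ26]{bizhu26}
Yuchen Bi and Jintian Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528, 2026.

\bibitem[CENV04]{cordero04}
D.~Cordero-Erausquin, B.~Nazaret, and C.~Villani, \emph{A mass-transportation approach to sharp {S}obolev and {G}agliardo--{N}irenberg inequalities}, Adv. Math. \textbf{182} (2004), no.~2, 307--332.

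\bibitem[CV26]{chodosh26}
Otis Chodosh and Noa Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186, 2026.

\bibitem[GL83]{gl83}
Mikhael Gromov and H.~Blaine Lawson, Jr., \emph{Positive scalar curvature and the {D}irac operator on complete {R}iemannian manifolds}, Inst. Hautes \'Etudes Sci. Publ. Math. (1983), no.~58, 83--196.

\bibitem[Gro86]{gromov86}
M.~Gromov, \emph{Large {R}iemannian manifolds}, Curvature and topology of {R}iemannian manifolds ({K}atata, 1985), Lecture Notes in Math., vol. 1201, Springer, Berlin, 1986, pp.~108--121.

\bibitem[Gut10]{guth10}
Larry Guth, \emph{Metaphors in systolic geometry}, Proceedings of the {I}nternational {C}ongress of {M}athematicians, {V}olume {II}, Hindustan Book Agency, New Delhi, 2010, pp.~745--768.

\bibitem[Gut11]{guth11}
Larry Guth, \emph{Volumes of balls in large {R}iemannian manifolds}, Ann. of Math. (2) \textbf{173} (2011), no.~1, 51--76.

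\bibitem[L\'eo14]{leonard14}
Christian L\'eonard, \emph{A survey of the {S}chr\"odinger problem and some of its connections with optimal transport}, Discrete Contin. Dyn. Syst. \textbf{34} (2014), no.~4, 1533--1574.

\bibitem[McC95]{mccann95}
Robert~J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. \textbf{80} (1995), no.~2, 309--323.

\bibitem[MS86]{milman86}
Vitali~D. Milman and Gideon Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, Lecture Notes in Math., vol. 1200, Springer, Berlin, 1986, With an appendix by M. Gromov.

\bibitem[Nab22]{nabutovsky22}
Alexander Nabutovsky, \emph{Linear bounds for constants in {G}romov's systolic inequality and related results}, Geom. Topol. \textbf{26} (2022), no.~7, 3123--3142.

\bibitem[Ope26]{openai26}
OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, github.com/openai/math, 2026.

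\bibitem[Pap20]{papasoglu20}
Panos Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30} (2020), no.~2, 574--587.

\bibitem[SY79]{schoen79}
R.~Schoen and S.~T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), no.~1-3, 159--183.

\bibitem[Vil09]{villani09}
C\'edric Villani, \emph{Optimal transport: old and new}, Grundlehren der mathematischen Wissenschaften, vol. 338, Springer, Berlin, 2009.

\bibitem[Zha26]{zhang26}
Heng Zhang, \emph{Uniform comparison of hyperbolic ball volumes on the universal cover}, arXiv:2607.10424, 2026.

\end{thebibliography}
\end{document}
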